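\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\ch}{\mathsf{c}}

\title{Positive bisectional curvature and the conical K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bando-Mok theorem and the Frankel conjecture for K\"ahler metrics with cone singularities along a simple normal crossing divisor. The conical K\"ahler-Ricci flow preserves nonnegative bisectional curvature if all cone angles are at most $\pi$, and this fails for every angle between $\pi$ and $2\pi$. For arbitrary angles, a pair carries a conical metric of positive and bounded bisectional curvature if and only if it is $\PP^n$ with at most $n+1$ hyperplanes. Without the upper bound the manifold is still $\PP^n$, but any number of hyperplanes can occur.
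\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact connected K\"ahler manifold of dimension $n\geq 2$, and let $D=D_1+\dots+D_N$ be a simple normal crossing divisor. Fix $\beta_i\in(0,1)$ and write $a_i=1-\beta_i$. K\"ahler-Einstein metrics with cone angle $2\pi\beta_i$ along $D_i$ have been studied in \cite{Don}, \cite{Brendle}, \cite{JMR}, \cite{CGP}, \cite{GP} and many other papers. Their parabolic counterpart is the conical K\"ahler-Ricci flow
\begin{equation}\label{CKRF}
\frac{\partial\omega}{\partial t}=-Ric(\omega)+2\pi\sum_i a_i[D_i].
\end{equation}
Its normalized versions differ from (\ref{CKRF}) by a rescaling. Short time existence is due to Chen-Wang \cite{CW1} for smooth $D$, and to Guo-Song \cite{GS} in general. Wang \cite{Wang} and Liu-Zhang \cite{LZ} obtained long time solutions as limits of smooth twisted flows, and Chen-Wang \cite{CW2} proved that the cone structure persists.

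These works extend Cao's theorem \cite{Cao} to cone metrics. The smooth theory has another classical part, which concerns positive curvature. The flow preserves nonnegative bisectional curvature (Bando \cite{Bando}, Mok \cite{Mok}), and positive bisectional curvature characterizes $\PP^n$ (Mori \cite{Mori}, Siu-Yau \cite{SY}). He-Sun \cite{HS} extended the latter to Sasaki manifolds and to certain orbifolds. In this paper we find what these two theorems become for arbitrary cone angles. We start with the definitions.

\begin{Def}\label{def metric}
A \emph{conical metric} is a smooth K\"ahler metric on $M\setminus D$ which, in charts where the components of $D$ are $\{z_i=0\}$, $i\leq k$, is uniformly equivalent to
\[\sum_{i\leq k}|z_i|^{-2a_i}|dz_i|^2+\sum_{i>k}|dz_i|^2.\]
It is \emph{H\"older} if it is of class $C^{\alpha}$ in the conical sense for some $\alpha\in(0,1)$ (see Definition \ref{def holder}). We write $\BK\geq c$ if
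\[R(u,\bar u,v,\bar v)\geq c\,R_0(u,\bar u,v,\bar v),\qquad R_0(u,\bar u,v,\bar v)=|u|^2|v|^2+|\langle u,v\rangle|^2,\]
for all $(1,0)$-vectors $u,v$ over $M\setminus D$. The metric has \emph{positive bisectional curvature} if $\BK\geq c$ for a constant $c>0$.
\end{Def}

\begin{Def}\label{def flow}
A \emph{weak flow} is a smooth solution of $\partial_t\omega=-Ric(\omega)$ on $(M\setminus D)\times[0,T]$, $T>0$, which is uniformly equivalent to a fixed conical metric. It is a \emph{strong flow} if it is also of class $C^{\alpha,\frac\alpha2}$ in the conical sense on $M\times[0,T]$.
\end{Def}

Every H\"older conical metric is the initial value of a strong flow, by \cite[Theorem 1.2]{CW1} and \cite[Theorem 1.5]{GS}. Our first theorem says that $\pi$ is the exact threshold for the Bando-Mok theorem.

\begin{thm}\label{thm flow}
\begin{enumerate}
\item Suppose all $\beta_i\leq\frac12$. If a strong flow satisfies $\BK\geq c$ at $t=0$, then on all of $[0,T]$ it satisfies $\BK\geq c/C$ if $c\geq0$, and $\BK\geq Cc$ if $c<0$. In particular, nonnegative and positive bisectional curvature are both preserved.
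\item Suppose $\beta_1>\frac12$ and the sequence
\begin{equation}\label{normal}
0\to TD_1\to TM|_{D_1}\to N_{D_1}\to0
\end{equation}
does not split holomorphically. Then no weak flow has bisectional curvature uniformly bounded below on a time interval of positive length.
\item For every $\beta\in(\frac12,1)$ there is a strong flow on $\PP^2$, with angle $2\pi\beta$ along a smooth conic, which has positive bisectional curvature at $t=0$, and whose bisectional curvature is unbounded below on every time interval of positive length.
\end{enumerate}
\end{thm}

\begin{rmk}
Products with $\PP^{n-2}$ show that nonnegative bisectional curvature is not preserved in any dimension $n\geq2$, for any $\beta\in(\frac12,1)$. For smooth $D$, Wang \cite{Wang} proved $|Ric|\leq C/t$ along the strong flow for a short time. Part 1 rests on the bound $|Rm|\leq Ct^{\frac\alpha2-1}$ for smooth $D$ and $\beta\leq\frac12$, and on a version of it at crossings (Proposition \ref{prop Rm}).
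\end{rmk}

Next we state the conical Frankel theorem. There is no restriction on the angles.

\begin{thm}\label{thm Frankel}
The following are equivalent.
\begin{enumerate}
\item There is a conical metric with positive bisectional curvature and bounded curvature.
\item There is a weak flow with $\BK\geq c$ on $[0,T]$, for some $c>0$.
\item $M\cong\PP^n$, and $D$ consists of at most $n+1$ hyperplanes.
\end{enumerate}
\end{thm}

In the smooth case an upper curvature bound is automatic. Here it is a real restriction, and the next theorem describes what happens without it.

\begin{thm}\label{thm unbounded}
Suppose there is a conical metric with positive bisectional curvature.
\begin{enumerate}
\item Then $M\cong\PP^n$. Each $D_i$ is a hyperplane, or else $n=2$, $D_i$ is a conic and $\beta_i>\frac12$.
\item If all $\beta_i\leq\frac12$, then $D$ consists of at most $n+1$ hyperplanes.
\end{enumerate}
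Conversely, the following hold.
\begin{enumerate}\setcounter{enumi}{2}
\item Given any number of hyperplanes in general position in $\PP^n$, there is a constant $C$ such that whenever $a=\max a_i<1/C$, there is a H\"older conical metric with $\BK\geq1-Ca$.
\item For a smooth conic in $\PP^2$ and every $\beta\in(\frac12,1)$, there is a H\"older conical metric with positive bisectional curvature.
\end{enumerate}
\end{thm}

\begin{rmk}
For smooth $D$ this is a complete classification: a hyperplane with any angle, or a plane conic with angle greater than $\pi$. It is also complete when all angles are at most $\pi$. For $n\geq3$ it determines all pairs $(M,D)$ that occur for some choice of angles.

Several questions are not settled here. We do not find the exact range of angles for $n+2$ or more hyperplanes, or decide which reducible plane curves containing a conic occur. We do not classify the pairs with $\BK\geq0$. We also do not decide whether every flow preserves $\BK\geq0$ when $\beta_1>\frac12$ and (\ref{normal}) splits.
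\end{rmk}

The usual reference metric has bisectional curvature bounded above, by Li-Rubinstein \cite[Appendix]{JMR}, and Shen \cite{Shen} constructed smoothings with a uniform upper bound. It is bounded below when all $\beta_i\leq\frac12$ \cite{CGP}, but not in general \cite[Lemma 3.14]{Rub}. This is why \cite{GP} and \cite{Wang} need a barrier function. Our last theorem shows that a lower bound can always be arranged. So part 2 of Theorem \ref{thm flow} describes an actual loss of a curvature bound, on every pair to which it applies.

\begin{thm}\label{thm lower}
For any $(M,D)$ and any angles, every K\"ahler class contains a H\"older conical metric $\omega_0$ with $\BK\geq-C$. Moreover, $\omega_0$ is the limit in $C^\infty_{loc}(M\setminus D)$ of smooth K\"ahler metrics $\omega_\epsilon$ on $M$ in the same class, which satisfy $\BK\geq-C$ and are locally equivalent to
\begin{equation}\label{model eps}
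\sum_{i\leq k}(\epsilon+|z_i|^2)^{-a_i}|dz_i|^2+\sum_{i>k}|dz_i|^2,
\end{equation}
with constants independent of $\epsilon$.
\end{thm}

The proofs use several ideas from earlier work. The curvature estimate for $\beta_i\leq\frac12$ is a parabolic version of Brendle's argument \cite{Brendle}. To deduce the preservation of positivity we use an integral estimate for the negative part of the curvature, in the spirit of \cite{BCW}, together with the barrier of Jeffres \cite{Jeffres}. Our constructions start from the remark in \cite{JMR} that $(|z|^{2\beta-2}-1)|dz|^2$ has large positive curvature, and use the regularization of \cite{CGP} and \cite{GP}.

Donaldson proposed the splitting of (\ref{normal}) as the condition for bounded curvature when $\beta>\frac12$; see Arezzo-Della Vedova-La Nave \cite{ADL}. Its necessity was recently proved by de Borbon \cite{dB}, by computing the leading term of the curvature. We need a version for weak flows, where only uniform equivalence and a time-integrated curvature bound are available, and where $D$ has crossings. We prove it in Section \ref{sec residue} by taking the residue of the connection.

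\section{Constructing the initial metrics and proof of Theorem \ref{thm lower}.}

We first fix the conventions.

\begin{Def}
The letters $C$ and $c_0$ denote positive constants that may change from line to line. Unless stated otherwise, they depend on the pair, the angles and the fixed background data. For a flow they also depend on $T$ and on the bounds in Definition \ref{def flow}. We write $A\asymp B$ if $A/C\leq B\leq CA$. We fix a smooth K\"ahler metric $\omega_M$ and defining sections $S_i$ of $D_i$, with Hermitian metrics such that $|S_i|<1$.
\end{Def}

\begin{Def}\label{def holder}
On sectors near $D$ we use the coordinates $\zeta_i=z_i^{\beta_i}$, in which the model metric is Euclidean. A metric is $C^\alpha$ (a flow is $C^{\alpha,\frac\alpha2}$) in the conical sense if its coefficients $g_{i\bar j}$ in these coordinates are uniformly H\"older up to $D$, and $g_{i\bar j}$ vanishes on $D_i$ for $j\neq i$. These are the classes of \cite{Don}, \cite{CW1}, \cite{GS}. The parabolic norm $\|u\|_{2+\alpha}$ controls $u$, its gradient, and the $C^{\alpha,\frac\alpha2}$-norms of $\partial_tu$ and $\ddb u$.
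\end{Def}

For a holomorphic germ $\gamma(s_1,s_2)$ at $0\in\CC^2$ and a function $\Phi$, put
\[\LL\Phi=\partial_{s_1}\partial_{s_2}\partial_{\bar s_1}\partial_{\bar s_2}(\Phi\circ\gamma)(0).\]
In a chart, $\LL$ depends only on $p=\gamma(0)$, $u=\gamma_{s_1}$, $v=\gamma_{s_2}$ and $w=\gamma_{s_1s_2}$. So we may take $\gamma=p+s_1u+s_2v+s_1s_2w$. For holomorphic $f$ we have $\LL|f|^2=|(f\circ\gamma)_{s_1s_2}|^2$. The next lemma turns lower curvature bounds into inequalities that are linear in the potential.

\begin{lem}\label{lem test}
If $\Phi$ is a K\"ahler potential, then $R(u,\bar u,v,\bar v)\geq-\LL\Phi$ for every $w$.
\end{lem}

\begin{proof}
We have $\LL\Phi=\Phi_{uv\bar u\bar v}+2\,\mathrm{Re}\,\Phi_{uv\bar w}+|w|^2$. The minimum over $w$ is $\Phi_{uv\bar u\bar v}-g^{i\bar j}\Phi_{uv\bar j}\Phi_{i\bar u\bar v}=-R(u,\bar u,v,\bar v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lower}:]
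Take $\omega_M$ in the given class. Put $\delta_i=a_i/2$ and, for $\epsilon\geq0$,
\[G_i(y)=(\epsilon+y)^{-a_i}\big(1-(\epsilon+y)^{\delta_i}\big),\qquad f_i(y)=\int_0^y\frac1x\int_0^xG_i(x')\,dx'\,dx.\]
Scale the Hermitian metrics so that $(\epsilon+|S_i|^2)^{\delta_i}\leq\frac12$ for all small $\epsilon$, and define
\[\omega_\epsilon=\omega_M+\kappa\sum_i\ddb f_i(|S_i|^2).\]
With $y=|S_i|^2$ and $\Theta_i$ the curvature of the Hermitian metric,
\[\ddb f_i(y)=G_i(y)\,y^{-1}\sqrt{-1}\partial y\wedge\bar\partial y-yf_i'(y)\Theta_i.\]
Since $yf_i'$ is bounded, $\omega_\epsilon$ is uniformly equivalent to (\ref{model eps}) for a small fixed $\kappa>0$. It is smooth for $\epsilon>0$ and H\"older conical for $\epsilon=0$.

By compactness, it suffices to bound the curvature from below at points $p$ close to a given $p_0\in M$, for small $\epsilon$. Let $I=\{i:p_0\in D_i\}$. The terms with $i\notin I$ are uniformly smooth near $p_0$. Multiplying the local equations of the $D_i$ by exponentials of quadratic polynomials, we get uniformly controlled coordinates, depending on $p$, such that
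\[|S_i|^2=|z_i|^2e^{\psi_i}\qquad(i\in I),\]
where $\psi_i$ and its purely holomorphic derivatives of order at most $2$ vanish at $p$.

Let $u,v$ be $\omega_\epsilon$-unit vectors at $p$. Regard $G_i=G_i(|z_i|^2)$ as a function of $z_i$, and choose
\[w^i=-(\log G_i)_{z_i}u^iv^i\quad(i\in I),\qquad w^i=0\quad(i\notin I).\]
Here $|w|$ denotes the Euclidean norm. The smooth terms contribute $O((1+|w|)^2)$ to $\LL$.

Fix $i\in I$ and drop the index. With $F_k=((y\partial_y)^kf)(|z|^2)$ we have
\[f(|S|^2)=F_0+F_1\psi+\tfrac12F_2\psi^2+O(\psi^3).\]
Modulo $s_1^2,s_2^2$ and their conjugates, each monomial of $\psi\circ\gamma$ contains both a holomorphic and an antiholomorphic variable. So in computing $\LL$, the remainder drops out, $F_2$ is not differentiated, and $F_1$ receives at most one derivative of each type. Now $F_1$ and $F_2$ are bounded, $|\partial_zF_1|\leq CG^{1/2}$, $|\partial_z\partial_{\bar z}F_1|\leq CG$, and $G|u^i|^2,G|v^i|^2\leq C$. Hence
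\[\LL f(|S|^2)=\LL F_0+O((1+|w|)^2).\]

Since $\partial_z\partial_{\bar z}F_0=G$, our choice of $w$ gives $\LL F_0=G(\log G)_{z\bar z}|u^iv^i|^2$. Put $Y=\epsilon+|z|^2$. Then
\[-(\log G)_{z\bar z}=a(\log Y)_{z\bar z}+\sum_{k\geq1}\frac{(Y^{k\delta})_{z\bar z}}k\geq\delta^2Y^{\delta-1},\qquad|(\log G)_z|^2\leq\frac CY.\]
Thus $-\LL F_0\geq c_0Y^{-\delta}|w^i|^2$. By Lemma \ref{lem test},
\[R(u,\bar u,v,\bar v)\geq\kappa c_0\sum_{i\in I}(\epsilon+|z_i|^2)^{-\delta_i}|w^i|^2-C(1+|w|)^2.\]
The right side is at least $-2C$ once $p$ is close to $p_0$ and $\epsilon$ is small.
\end{proof}

On $\PP^n$ the same mechanism gives positive curvature.

\begin{prop}\label{prop hyperplanes}
Part 3 of Theorem \ref{thm unbounded} holds.
\end{prop}

\begin{proof}
In this proof, constants depend only on the arrangement. Let $\ell_i$ be unit linear forms on $\CC^{n+1}$ defining the hyperplanes. By general position there are $\delta,K>0$ with the following properties. For $|x|=1$, the set $I=\{i:|\ell_i(x)|<\delta\}$ has at most $n$ elements. Moreover, any values $\ell_i(w)$, $i\in I$, are attained by some $w$ with $|w|^2\leq K\sum_I|\ell_i(w)|^2$. Define
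\[\Psi=|x|^2+2K\sum_i\big(|\ell_i|^{2\beta_i}|x|^{2a_i}-|\ell_i|^2\big),\qquad\omega=\ddb\log\Psi.\]
Since $\Psi(\lambda x)=|\lambda|^2\Psi(x)$ and $\Psi\asymp|x|^2$, the form $\omega$ is defined on $\PP^n\setminus D$.

Step 1. Fix a unit vector $x$ outside the hyperplanes, and let $\zeta_i=\ell_i^{\beta_i}$. Near $x$,
\[\Psi=|x|^2+2K\sum_I\big(|\zeta_i|^2-|\ell_i|^2\big)+2K\sum_I|\zeta_i|^2\rho_i+E,\]
where $\rho_i=|x|^{2a_i}-1$ and $E$ collects the terms with $i\notin I$. The derivatives of $\rho_i$ and $E$ of order at most $4$ are $O(a)$ at $x$. Let $m=|dx|^2+\sum_I|d\zeta_i|^2$. Then
\[\ddb\Psi=|dx|^2+2K\sum_I\big(\beta_i^2|\ell_i|^{-2a_i}-1\big)|d\ell_i|^2+O(a)\,m.\]
As $\beta_i^2|\ell_i|^{-2a_i}-1\geq-2a$, we get $\ddb\Psi\asymp m$ for small $a$. The form $\omega$ is the quotient of $\Psi^{-1}\ddb\Psi$ by the radial direction, and the radial vector has bounded $m$-norm. So $\omega$ is a conical metric. It is H\"older because $\Psi$ is a smooth function of $x$ and the $|\ell_i|^{2\beta_i}$.

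Step 2. Let $u,v\in\CC^{n+1}$ be $m$-unit vectors at $x$. Choose $w$ as above with
\[\ell_i(w)=a_i\,\ell_i(u)\ell_i(v)/\ell_i(x)\qquad(i\in I).\]
Then $(\zeta_i\circ\gamma)_{s_1s_2}=0$. So $\LL|\zeta_i|^2=0$, and the Leibniz rule gives $|\LL(|\zeta_i|^2\rho_i)|+|\LL E|\leq Ca(1+|w|)^2$. Therefore, for small $a$,
\[-\LL\Psi\geq-|w|^2+2K\sum_I|\ell_i(w)|^2-Ca(1+|w|)^2\geq|w|^2-Ca(1+|w|)^2\geq-2Ca.\]

Step 3. Tangent vectors of $\PP^n$ lift to vectors $u,v$ with $\partial\Psi(u)=\partial\Psi(v)=0$. For these, with subscripts denoting derivatives of $\Psi\circ\gamma$,
\[-\LL\log\Psi=-\frac{\LL\Psi}\Psi+\frac{\Psi_{1\bar1}\Psi_{2\bar2}+|\Psi_{1\bar2}|^2+|\Psi_{12}|^2}{\Psi^2}\geq(1-Ca)R_0(u,\bar u,v,\bar v),\]
where $R_0$ is taken with respect to $\omega$. Lemma \ref{lem test} completes the proof.
\end{proof}

\begin{prop}\label{prop conic}
Part 4 of Theorem \ref{thm unbounded} holds.
\end{prop}

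\begin{proof}
Let $D=\{x\cdot x=0\}$, where $x\cdot x=\sum x_i^2$. Define $\sigma\geq0$ on $\PP^2\setminus D$ by $\cosh\sigma=|x|^2/|x\cdot x|$, and abbreviate $\sh=\sinh\sigma$, $\ch=\cosh\sigma$. Let $\eta(\sigma)$ be a smooth even function with $\eta(0)=0$, to be chosen, and put $k=e^\eta$. Solve
\[y=k\,\sh\,y',\qquad y'(0)=1,\qquad\Phi'=y.\]
Then $y$ is smooth and odd, so $\Phi(\sigma)=F(\ch)$ with $F$ smooth. We take the $SO(3)$-invariant form $\omega=\ddb\Phi$.

Step 1: the curvature. On the double cover $\{x\cdot x=1\}$ use the coordinates
\[x=\big(\sqrt{1-w^2}\cosh Z,\ \sqrt{-1}\sqrt{1-w^2}\sinh Z,\ w\big),\]
so that $|x|^2=|1-w^2|\cosh(Z+\bar Z)+|w|^2$. Every orbit meets $w=0$, where $\sigma=Z+\bar Z$. Up to terms which do not affect the curvature at $w=0$, the potential is
\[\Phi(Z+\bar Z)+p\,|w|^2-m\,\mathrm{Re}\,w^2+\tfrac14q\,|w|^4,\]
where $p=F'=ky'$, $m=\ch p$ and $q=\ch F'+(2+\ch^2)F''$. Here $F''=y'(1-k\ch)/\sh^2$ and $m'=y'(\ch-k)/\sh$. So the metric is $\mathrm{diag}(y',ky')$. Up to symmetries, the nonzero curvature components are
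\[R_{Z\bar ZZ\bar Z}=-y'(\log y')'',\qquad R_{Z\bar Zw\bar w}=-p(\log p)'',\]
\[R_{w\bar ww\bar w}=-q+(m')^2/y',\qquad R_{Z\bar wZ\bar w}=y'(m'/y')'.\]
In the corresponding unitary frame this gives
\begin{equation}\label{conic R}
y'\sh^2R(u,\bar u,v,\bar v)=A|u_1v_1|^2+P|u_1v_2+u_2v_1|^2+\frac B{k^2}|u_2v_2|^2+\frac{2E}k\,\mathrm{Re}(u_1v_1\overline{u_2v_2}),
\end{equation}
where
\[P=\frac{\sh\eta'+\ch-k}k,\quad A=\sh^2\eta''+P,\quad B=k^2+k\ch-2,\quad E=k\ch-1-k\sh\eta'.\]
Suppose that, for $\sigma>0$,
\begin{equation}\label{conic cond}
0<\eta'\leq\tanh\sigma,\qquad\sh^2\eta''+\sh\eta'/k\geq2\ch\sinh\eta.
\end{equation}
The first condition gives $1<k\leq\ch$, $P>0$ and $|E|\leq k\ch-1<B$. The second is equivalent to $A\geq k\ch-1$. Hence $E^2<AB$, and (\ref{conic R}) is positive for $\sigma>0$.

Step 2: the choice of $\eta$. Put $\nu=2\beta-1\in(0,1)$, $\delta=(1-\nu)/3$, and
\[\eta=\frac\nu\delta\log\vartheta,\qquad\vartheta=\frac{\cosh\delta\sigma+\lambda}{1+\lambda},\qquad\lambda\geq1.\]
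Then $0<\eta'\leq\nu\tanh\delta\sigma$, which gives the first condition. Also $1\leq\vartheta\leq e^{\delta\sigma}$, and
\[\eta''\geq\frac{\nu\delta\lambda\cosh\delta\sigma}{(1+\lambda)^2\vartheta^2},\qquad2\sinh\eta\leq2k\eta\leq\frac{2\nu k\cosh\delta\sigma}{\delta(1+\lambda)}.\]
So $2\sinh\eta\leq4\delta^{-2}e^{(1-\delta)\sigma}\eta''$, and therefore
\begin{equation}\label{conic far}
\sh^2\eta''\geq c_0e^{\delta\sigma}\cdot2\ch\sinh\eta\qquad(\sigma\geq1),
\end{equation}
with $c_0$ independent of $\lambda$. This gives the second condition for $\sigma\geq\sigma_0$, with $\sigma_0$ independent of $\lambda$.

As $\lambda\to\infty$, we have $\lambda\eta\to\eta_0=\frac\nu\delta(\cosh\delta\sigma-1)$ smoothly on $[0,\sigma_0]$. Comparison of Taylor coefficients shows that $\sigma^2\eta_0''\geq2\eta_0$, $\sigma\eta_0'\geq2\eta_0$ and $\sh^2/\sigma^2+\sh/\sigma\geq\ch+1$. Hence
\[\sigma^{-2}\big(\sh^2\eta_0''+\sh\eta_0'-2\ch\eta_0\big)\geq2\sigma^{-2}\eta_0\geq\nu\delta.\]
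So (\ref{conic cond}) holds everywhere for a large $\lambda$, which we now fix.

Step 3: the two ends. Let $b=\eta''(0)>0$. As $\sigma\to0$, the quotients of $A,B,P,E$ by $\sigma^2/2$ tend to $1+3b$, $1+3b$, $1+b$, $1-b$. So the curvature is positive at $\sigma=0$.

As $\sigma\to\infty$, we have $k\asymp e^{\nu\sigma}$, $y$ has a finite positive limit, and $y'\asymp e^{-2\beta\sigma}$. The quantities $P$, $B/k^2$ and $y'\sh^2$ are all $\asymp e^{(1-\nu)\sigma}$. Moreover $A\geq P$, and $E^2/AB\to0$ by (\ref{conic far}). So (\ref{conic R}) gives a uniform positive lower bound.

Finally, $\ch=1/|S|$ for the Fubini-Study norm of $S=x\cdot x$. Thus
\[\omega=m\,\omega_{FS}+\frac{y'\ch(\ch-k)}{\sh^2}\sqrt{-1}\,\partial\log|S|\wedge\bar\partial\log|S|.\]
The first coefficient has a positive limit at $D$. The second is $|S|^{2\beta}(c_1+O(|S|^\delta))$ with $c_1>0$, and these expansions may be differentiated in $\sigma$. So $\omega$ is a H\"older conical metric of angle $2\pi\beta$.
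\end{proof}

The last examples come from weighted Sasaki spheres, as in \cite{HS}.

\begin{prop}\label{prop toric}
Let $D\subset\PP^n$ consist of at most $n+1$ hyperplanes, with any angles. Then there is a weak flow with bounded curvature and $\BK\geq c>0$.
\end{prop}

\begin{proof}
We may assume that the $D_i$ are coordinate hyperplanes, and we put $\beta_i=1$ for the remaining coordinates. Let $\CC$ act on $\CC^{n+1}\setminus0$ by $\zeta_i\mapsto e^{\beta_i\lambda}\zeta_i$. K\"ahler reduction of the flat metric gives a torus invariant Sasaki structure on the ellipsoid $\sum\beta_i|\zeta_i|^2=1$, whose Reeb field generates the action of $\sqrt{-1}\mathbb R$.

Define $\tau(\zeta)$ by $\sum\beta_i|\zeta_i|^2e^{-\beta_i\tau}=1$. Since the ellipsoid is strictly pseudoconvex, $\ddb\tau$ is a transverse K\"ahler form. A transverse covector is a form $\sum\xi_id\zeta_i$ which annihilates the orbits, and its squared norm in the reduced metric is
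\[H=\sum e^{\beta_i\tau}|\xi_i|^2.\]
So $\log H-(\min\beta_i)\tau$ is plurisubharmonic, and the transverse bisectional curvature is positive.

The second basic cohomology of the sphere is one dimensional. Hence the Sasaki-Ricci flow has a unique short time solution \cite{SWZ}. It is torus invariant, and it stays positively curved for a short time by continuity. On each slice $\{\zeta_k=1\}$ it is, after rescaling, a smooth torus invariant K\"ahler-Ricci flow. The substitution $\zeta_i=z_i^{\beta_i}$ intertwines our action with scalar multiplication of $z$. It therefore gives a well defined weak flow on $\PP^n$ with the required properties.
\end{proof}

\section{Rational curves and proof of Theorem \ref{thm unbounded}.}

Let $Y$ be a compact K\"ahler manifold and $Z\subset Y$ a proper analytic subset. Let $H$ be a Hermitian metric on $T^*Y$ over $Y\setminus Z$, not necessarily continuous, which is locally bounded above on $Y$. We call $H$ \emph{negative} if there is a K\"ahler form $\theta$ on $Y$ such that $e^{-\varphi}H$ is plurisubharmonic on the total space, for the local potentials $\varphi$ of $\theta$. The dual of a conical metric with positive bisectional curvature is negative, with $Z=D$ and $\theta$ a small multiple of $\omega_M$.

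\begin{lem}\label{lem degree}
Let $H$ be negative, let $f:\PP^1\to Y$ be nonconstant with image not in $Z$, and let $L\subset f^*T^*Y$ be a line subbundle. Suppose that at finitely many points $p$, a local frame $\xi$ of $L$ satisfies $H(\xi)\leq C|t|^{2\nu_p}$, where $t$ is a coordinate centered at $p$. Then $\sum\nu_p<-\deg L$.
\end{lem}

\begin{proof}
The function $\log H(\xi)-\varphi\circ f$ is subharmonic, because its exponential stays subharmonic after multiplying $\xi$ by any holomorphic function. It is bounded above, so it extends across $f^{-1}(Z)$. The currents $\frac1{2\pi}\ddb\log H(\xi)$ represent $-c_1(L)$ and dominate $\sum\nu_p\delta_p+\frac1{2\pi}f^*\theta$.
\end{proof}

\begin{lem}\label{lem Pn}
If $Y$ carries a negative $H$, then $Y$ is a projective space.
\end{lem}

\begin{proof}
Let $m=\dim Y$. The function $\log\det(e^{-\varphi}H)$ is plurisubharmonic. This is classical when $H$ is smooth, and follows by convolution in general. It extends across $Z$, so $-K_Y$ is big. Hence $Y$ is Moishezon and K\"ahler, thus projective, and it is uniruled by \cite{MM}.

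Let $f$ be a rational curve through a point outside $Z$. By Lemma \ref{lem degree}, all summands of $f^*TY$ have positive degree. One has degree at least $2$ since $df\neq0$. So $\deg f^*TY\geq m+1$. By Cho-Miyaoka-Shepherd-Barron \cite{CMS}, a uniruled projective $m$-fold in which all rational curves through a general point have anticanonical degree at least $m+1$ is $\PP^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm unbounded}:]
Parts 3 and 4 are Propositions \ref{prop hyperplanes} and \ref{prop conic}. For parts 1 and 2, let $H$ be the dual of the given metric. Lemma \ref{lem Pn} gives $M\cong\PP^n$.

Step 1: the components. Locally $H(\xi)\asymp\sum|z_j|^{2a_j}|\xi_j|^2$, where $a_j=0$ for coordinates that do not define $D$. The function $e^{-\varphi}H$ extends plurisubharmonically across $D$. At a point of $D_1$ outside the other components, its value is the limit of its averages over the circles $|z_1|=r$. So the extension is again a Hermitian form there, comparable to $\sum_{j\neq1}|z_j|^{2a_j}|\xi_j|^2$. Its kernel is the conormal line, so it descends to a negative metric on $T^*D_1$. By Lemma \ref{lem Pn}, $D_1\cong\PP^{n-1}$.

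Let $d=\deg D_1$ and $\OO_{\PP^n}(1)|_{D_1}=\OO(e)$. Then $d=e^{n-1}$, and adjunction gives $e(n+1-d)=n$. So $d=1$, or $n=d=2$.

Step 2: conics. Suppose $D_1$ is a conic. Take a general tangent line, and let $L=\OO(-1)$ be its conormal bundle. In suitable coordinates at the point of tangency, $D_1=\{z=0\}$ and the line is $\{z=t^2\}$. The frame $\xi=dz-2t\,dt$ has $H(\xi)\leq C(|t|^{4a_1}+|t|^2)$. Lemma \ref{lem degree} gives $\min(2a_1,1)<1$, that is, $\beta_1>\frac12$. This proves part 1.

Step 3: $n+2$ hyperplanes. Suppose $D_1,\dots,D_{n+2}$ are hyperplanes. Their equations satisfy one linear relation, with all coefficients nonzero. So we may scale them so that
\[\ell:=\ell_1+\ell_2=\ell_3+\dots+\ell_{n+2}.\]
Join a general point $p\in D_1\cap D_2$ to the point $q=D_3\cap\dots\cap D_{n+2}$. This line is not contained in $D$, and it lies in the hyperplane $\{\ell=0\}$. Let $L=\OO(-1)$ be the conormal bundle of that hyperplane, restricted to the line. In affine coordinates, $L$ is spanned by $d\ell_1+d\ell_2$ near $p$, and by $d\ell_3+\dots+d\ell_{n+2}$ near $q$. Lemma \ref{lem degree} gives
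\[\min(a_1,a_2)+\min(a_3,\dots,a_{n+2})<1.\]
So some $\beta_i$ exceeds $\frac12$. Together with Step 2, this proves part 2.
\end{proof}

\section{Local residue of the connection.\label{sec residue}}

In this section no regularity along $D$ is assumed beyond uniform equivalence.

\begin{prop}\label{prop residue}
Suppose $\beta_1>\frac12$. Let $g_t$, $t\in[t_1,t_2]$, be a smooth family of uniformly equivalent conical metrics, and let $\mu$ be a probability measure on $[t_1,t_2]$. Suppose
\[\int|Rm(g_t)|\,d\mu(t)\leq C\quad\textrm{on}\ M\setminus D.\]
Then there is $V\in H^0(D_1,TM\otimes N_{D_1}^{-1})$ which splits (\ref{normal}) and is tangent to $D_k$ along $D_1\cap D_k$ for every $k\neq1$.
\end{prop}

\begin{proof}
Work in a polydisc in which $D_1=\{z_1=0\}$, and put $\lambda_j=|z_j|^{a_j}$, so that $|dz_j|\asymp\lambda_j$. Let $\Gamma^k_{ij}$ be the $\mu$-average of the Christoffel symbols. These are the symbols of a connection, and
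\begin{equation}\label{dbar Gamma}
|\partial_{\bar l}\Gamma^k_{ij}|\leq C\frac{\lambda_k}{\lambda_i\lambda_j\lambda_l}.
\end{equation}

Step 1. Fix $z'=(z_2,\dots,z_n)$ outside the other components, and consider the disc in the variable $z_1$. Put $\Lambda_1=1$ and $\Lambda_k=\lambda_k$ for $k\geq2$. The function $F=\int|dz_k|^2_{g_t}d\mu$ is at most $C\Lambda_k^2$. The Bochner formula and Jensen's inequality give
\[F_{1\bar1}\geq c_0\sum_j\lambda_j^2|\Gamma^k_{1j}|^2-C\Lambda_k^2|z_1|^{-2a_1}.\]
So $F+C\Lambda_k^2|z_1|^{2\beta_1}$ is bounded and subharmonic on the punctured disc, hence on the disc. Its Riesz mass on a smaller disc is controlled by its supremum, and thus
\begin{equation}\label{L2}
\int_{|z_1|<1/2}\sum_j\lambda_j^2|\Gamma^k_{1j}|^2\leq C\Lambda_k^2.
\end{equation}

Step 2. Since $a_1<\frac12$, (\ref{dbar Gamma}) gives $\partial_{\bar1}\Gamma^k_{1j}=O(|z_1|^{-3/2})$. The Cauchy transform of this function is $O(|z_1|^{-1/2})$. After subtracting it from $\Gamma^k_{1j}$, we are left with a holomorphic function on the punctured disc. By (\ref{L2}), this function has no pole if $j\geq2$, and at most a simple pole if $j=1$. Therefore, as $z_1\to0$,
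\begin{equation}\label{limits}
z_1\Gamma^k_{11}\to V^k(z'),\qquad z_1\Gamma^k_{1j}\to0\quad(j\geq2),\qquad|V^k|\leq C\Lambda_k.
\end{equation}
The convergence is locally uniform away from the other components. There we may repeat the argument in coordinates in which $\partial_1$ is replaced by $\partial_1+\partial_i$. This gives $z_1\Gamma^k_{ij}\to0$ also for $i,j\geq2$.

Hence, for any smooth connection $\nabla^0$, the tensor $S_1(\nabla-\nabla^0)$ has a limit along $D_1$, given locally by $V^k\partial_k\otimes dz_1\otimes dz_1$. So the $V^k$ define a section $V$ of $TM\otimes N_{D_1}^{-1}$ over $D_1$ minus the other components.

Step 3. For $l\geq2$, (\ref{dbar Gamma}) gives $\partial_{\bar l}(z_1\Gamma^k_{11})=O(|z_1|^{1-2a_1})\to0$. So $V$ is holomorphic. By the bound in (\ref{limits}) it extends to all of $D_1$, and $V^k=0$ on $D_k$ for $k\neq1$.

It remains to compute the normal component. For fixed $z'$, the function
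\[G=\int\log\det g_t\,d\mu+a_1\log|z_1|^2\]
is bounded, and $z_1\partial_1G=z_1\sum_k\Gamma^k_{1k}+a_1\to V^1+a_1$. The average of $z_1\partial_1G$ over $|z_1|=r$ is half the derivative in $\log r$ of the average of $G$. So the limit is zero, and $V^1=-a_1$. Dividing $V$ by $-a_1$ gives the splitting.
\end{proof}

\begin{lem}\label{lem average}
If a weak flow has $\BK\geq-K$ on $[t_1,t_2]$, where $t_1<t_2$, then the curvature hypothesis of Proposition \ref{prop residue} holds for the normalized Lebesgue measure.
\end{lem}

\begin{proof}
A curvature tensor with nonnegative bisectional curvature is bounded by a dimensional multiple of its scalar curvature. Applying this to $R+KR_0$ gives $|Rm|\leq C\,\mathrm{Scal}+C'$. Moreover $\int_{t_1}^{t_2}\mathrm{Scal}\,dt=\log\big(\omega(t_1)^n/\omega(t_2)^n\big)$ is bounded.
\end{proof}

\section{Curvature estimate for the flow and proofs of the main results in the introduction.}

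Put $r_i=|S_i|^{\beta_i}$. Let $\rho$ be the second smallest of $r_1,\dots,r_N$, with $\rho=1$ if $N=1$. Near the crossings, $\rho$ is comparable to the distance from them.

We use the Schauder estimate for the flat cone $\CC_\beta\times\CC^{n-1}$, from \cite{CW1} and \cite[Corollary 1.2]{GS}. Let $0<\alpha<\min(1,\frac1\beta-1)$. If $u$ is continuous on the unit parabolic cylinder $Q_1$ and $C^2$ away from the singular set, then
\begin{equation}\label{Schauder}
\|u\|_{2+\alpha,Q_{1/2}}\leq C\big(\|u\|_{C^0(Q_1)}+\|(\partial_t-\Delta_\beta)u\|_{C^{\alpha,\alpha/2}(Q_1)}\big).
\end{equation}

\begin{prop}\label{prop Rm}
Suppose all $\beta_i\leq\frac12$. Then a strong flow of class $C^{\alpha,\frac\alpha2}$ satisfies
\[|Rm|\leq C\big(t^{\frac\alpha2-1}+\rho^{\alpha-2}\big)\quad\textrm{on}\ (M\setminus D)\times(0,T].\]
\end{prop}

\begin{proof}
Fix $(x,t)$, and let $d$ be a small fixed multiple of $\min(\sqrt t,\rho(x))$. A backward cylinder of radius comparable to $d$ about $(x,t)$ meets at most one component of $D$, say $D_1$. On it the other $\zeta_j$ are ordinary holomorphic coordinates.

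Rescale by $d^{-2}$ and put $\epsilon=d^\alpha$. After scaling $z_1$ and making a linear change of the other coordinates, the flow is $O(\epsilon)$-close in $C^{\alpha,\frac\alpha2}$ to the flat cone $\omega_\beta$, where $\beta=\beta_1$. It suffices to prove $|Rm|\leq C\epsilon$ in the interior of the rescaled cylinder. If the cylinder misses $D$, this is the usual interior estimate. So we assume it is centered on $D_1$, and we shrink it finitely many times without comment. The index $1$ refers to $\zeta=z_1^\beta$, and $p,q$ denote tangential indices.

Step 1: tangential derivatives. At the initial time of the cylinder, $\omega-\omega_\beta$ lies between $\pm C\epsilon\omega_\beta$. By the local $\partial\bar\partial$-lemma it has a potential $u$ with $L^1$-norm $O(\epsilon)$. The mean value inequality for the plurisubharmonic functions $C\epsilon(|\zeta|^2+|z'|^2)\pm u$ then gives $|u|\leq C\epsilon$. Extend $u$ in time by integrating $\log(\omega^n/\omega_\beta^n)$. We obtain
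\[\omega=\omega_\beta+\ddb u,\qquad\partial_tu=\log\det(\delta_{ij}+u_{i\bar j}),\]
and (\ref{Schauder}) gives $\|u\|_{2+\alpha}\leq C\epsilon$.

The equation is invariant under translations in $t$ and $z'$. A difference quotient of $u$ in these directions is $O(\epsilon)$. It solves a linear equation whose coefficients are $O(\epsilon)$-close in $C^{\alpha,\frac\alpha2}$ to those of $\partial_t-\Delta_\beta$. So (\ref{Schauder}) and the standard absorption argument bound it in $\|\cdot\|_{2+\alpha}$. Repeating this once more in $z'$, we get
\begin{equation}\label{tangential}
\|\partial_tu\|_{2+\alpha}+\|\nabla_{z'}u\|_{2+\alpha}+\|\nabla^2_{z'}u\|_{2+\alpha}\leq C\epsilon.
\end{equation}

Step 2: normal derivatives. The assumption on the angle enters only in the next claim. For $\beta<\frac12$, compare \cite[Proposition A.1]{Brendle}.

\begin{clm}\label{clm 2d}
Let $\beta\leq\frac12$. Suppose $v$ is bounded on the unit disc of $\CC_\beta$, and $v_{\zeta\bar\zeta}=f\in C^\alpha$ away from the vertex. Then $|v_{\zeta\zeta}|\leq C(\|v\|_{C^0}+\|f\|_{C^\alpha})$ on the disc of radius $\frac12$.
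\end{clm}

To see this, normalize the norms to be at most $1$ and subtract $f(0)|\zeta|^2$ from $v$. Then $v_{z\bar z}=O(|z|^{\theta-2})$ with $\theta=(2+\alpha)\beta$, and we may decrease $\alpha$ so that $\theta\neq1$. Since $v$ is bounded, it is the sum of a Newtonian potential and a harmonic function on the whole disc. Hence
\[|v_z|+|v_{\bar z}|\leq C(1+|z|^{\theta-1})\leq C|z|^{2\beta-1}.\]
This says that $|\nabla v|\leq C|\zeta|$ in the cone metric. The interior Schauder estimate on discs of radius comparable to $|\zeta|$ proves the claim.

By (\ref{tangential}), we can apply the claim to $u_{\bar p}$ and $u_{\bar p\bar q}$ on each transversal disc. We get $u_{11\bar p},\,u_{11\bar p\bar q}=O(\epsilon)$.

Step 3: the curvature. All tangential derivatives of $g_{i\bar j}$ of first and second order are $O(\epsilon)$. So are $\partial_1g_{p\bar j}=\partial_pg_{1\bar j}$ and $\partial_1g_{1\bar p}=u_{11\bar p}$. Since $\partial_1\log\det g=\partial_1\partial_tu=O(\epsilon)$, so is $\partial_1g_{1\bar1}$. It follows that
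\[R_{p\bar qi\bar j}=-\partial_p\partial_{\bar q}g_{i\bar j}+O(\epsilon^2)=O(\epsilon),\qquad R_{1\bar p1\bar q}=-u_{11\bar p\bar q}+O(\epsilon^2)=O(\epsilon).\]
Up to symmetries, only $R_{1\bar p1\bar1}$ and $R_{1\bar11\bar1}$ remain. They are bounded in turn by means of $Ric_{1\bar p}$ and $Ric_{1\bar1}$, because $Ric=-\ddb\partial_tu=O(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm flow}:]
Part 2 follows from Lemma \ref{lem average} and Proposition \ref{prop residue}. For part 3, start the strong flow at the metric of Proposition \ref{prop conic}. On a conic $D\cong\PP^1$ we have $T\PP^2|_D\cong\OO(3)\oplus\OO(3)$, while $TD=\OO(2)$ and $N_D=\OO(4)$. So (\ref{normal}) does not split, and part 2 applies. We now prove part 1.

Step 1: a differential inequality. Let $m(x,t)$ be the minimum of $R(u,\bar u,v,\bar v)/R_0(u,\bar u,v,\bar v)$. In evolving unitary frames, $(\partial_t-\Delta)R=Q(R)$ with $Q$ quadratic. Mok \cite{Mok} proved that if an algebraic K\"ahler curvature tensor $W$ has nonnegative bisectional curvature and $W(u,\bar u,v,\bar v)=0$, then $Q(W)(u,\bar u,v,\bar v)\geq0$. Apply this to $W=R-mR_0$, and note that $|Q(R)-Q(W)|\leq C|m||Rm|$. By Proposition \ref{prop Rm},
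\begin{equation}\label{m ineq}
(\partial_t-\Delta)m\geq-C_1U|m|,\qquad U=t^{\frac\alpha2-1}+\sum_ir_i^{\alpha-2}.
\end{equation}
This holds on $(M\setminus D)\times(0,T]$ in the barrier sense. It also holds in the sense of distributions, since $m$ is locally semiconcave.

Step 2: a barrier. The function $\psi=\sum_ir_i^\alpha$ lies between $0$ and $N$, and satisfies
\[\Delta\psi\geq c_0\sum_ir_i^{\alpha-2}-C,\qquad|\nabla\psi|^2\leq C\sum_ir_i^{2\alpha-2}.\]
Since $2\alpha-2>\alpha-2$, for any $C'$ there are $K,L>0$ such that
\begin{equation}\label{psi ineq}
K\Delta\psi-3K^2|\nabla\psi|^2+\tfrac\alpha2Lt^{\frac\alpha2-1}\geq C'U.
\end{equation}
Take $C'$ large, and define
\[b=c\,\exp\Big(\mathrm{sgn}(c)\big(K(\psi-N)-Lt^{\alpha/2}\big)\Big).\]
Then $b\leq c$ at $t=0$, and $(\partial_t-\Delta)b\leq-C_1U|b|$ by (\ref{psi ineq}). Let $h=\max(b-m,0)$. It is continuous on $(M\setminus D)\times[0,T]$ and vanishes at $t=0$. Moreover,
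\begin{equation}\label{h ineq}
(\partial_t-\Delta)h\leq C_1Uh,\qquad h\leq C\big(t^{\frac\alpha2-1}+\rho^{\alpha-2}\big).
\end{equation}
Since $|b|\asymp|c|$, it suffices to show that $h\equiv0$.

Step 3: removing the divisor. Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put
\[\chi_j=\prod_i\chi\big(-j^{-1}\log|S_i|^2\big),\qquad e_j=|\Delta\chi_j|+|\nabla\chi_j|^2.\]
Then $e_j\leq Cj^{-1}+Cj^{-2}\sum_ir_i^{-2}\mathbf 1_{\Omega_i}$, where $\Omega_i=\{j\leq-\log|S_i|^2\leq2j\}$. For each $i$ we have $\rho^{\alpha-2}\leq1+\sum_{k\neq i}r_k^{\alpha-2}$. In the model metric, $r_k^{\alpha-2}$ is integrable in the variable $z_k$, and the integral of $r_i^{-2}\mathbf 1_{\Omega_i}$ in the variable $z_i$ is $O(j)$. Hence
\begin{equation}\label{cutoff}
\int_Mh\,e_j\,\omega^n\leq Cj^{-1}t^{\frac\alpha2-1}.
\end{equation}

The function $f_j=\chi_j^2e^{-K\psi}$ has compact support in $M\setminus D$. By the Cauchy-Schwarz inequality and (\ref{psi ineq}),
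\[\Delta f_j\leq\big(-K\Delta\psi+3K^2|\nabla\psi|^2\big)f_j+Ce_j\leq\big(-C'U+Ct^{\frac\alpha2-1}\big)f_j+Ce_j.\]
We also have $|\partial_t\omega^n|\leq C_2U\omega^n$ by Proposition \ref{prop Rm}. If $C'\geq C_1+C_2$, then (\ref{h ineq}) and (\ref{cutoff}) give
\[\frac d{dt}\int_Mhf_j\,\omega^n\leq Ct^{\frac\alpha2-1}\Big(\int_Mhf_j\,\omega^n+\frac1j\Big).\]
The integral vanishes at $t=0$, and $t^{\frac\alpha2-1}$ is integrable. Gronwall's lemma gives $\int hf_j\,\omega^n\leq C/j$ on $[0,T]$. Letting $j\to\infty$, we get $h\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Frankel}:]
By Proposition \ref{prop toric}, statement 3 implies statements 1 and 2.

Conversely, assume 1 or 2. Theorem \ref{thm unbounded} gives $M\cong\PP^n$. Proposition \ref{prop residue} applies to every component with $\beta_i>\frac12$. In case 1 we use a Dirac measure, and in case 2 we use Lemma \ref{lem average}.

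A conic component would have $\beta_i>\frac12$ by Theorem \ref{thm unbounded}, but its normal sequence does not split. So all components are hyperplanes.

Suppose there are at least $n+2$ of them. By part 2 of Theorem \ref{thm unbounded}, we may assume $\beta_1>\frac12$. Proposition \ref{prop residue} gives a nonzero section of $T\PP^n(-1)|_{D_1}$ which is tangent to all the other hyperplanes. By the Euler sequence, it comes from a nonzero vector $x\in\CC^{n+1}$. Tangency to $D_k$ means that $\ell_k(x)=0$. But $n+1$ hyperplanes in general position have no common point. This contradiction proves statement 3.
\end{proof}

\end{document}
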